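# Integrality of mirror maps on arbitrary cones, and the conjectures of Bleau and Sheridan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the integrality theorems of Krattenthaler–Rivoal and Delaygue to factorial ratios on arbitrary pointed rational cones. We include the extra logarithmic terms that occur for toric Calabi–Yau complete intersections. This proves both integrality conjectures of Bleau and Sheridan, which contain the Batyrev–van Straten conjecture on the integrality of mirror maps. We prove their positivity conjecture, in a stronger form, for all hypersurfaces and all nef partitions, and we show that it is false in general. In one variable we give an exact formula for the largest integral root of a mirror map.

## 1. Introduction

Write $\mathbb N=\{0,1,2,\dots\}$ and $H_n=\sum_{i=1}^n1/i$. A series is *integral* if its coefficients lie in $\mathbb Z$, and *$p$-integral* if they lie in $\mathbb Z_p$.

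### 1.1. Previous results

Let $N_1,N_2,\dots$ be finitely many positive integers, and put

$$A(m)=\prod_j\Big(m!^{-\varphi(N_j)}\prod_{d\mid N_j}(dm)!^{\,\mu(N_j/d)}\Big).\tag{1}$$

Extending work of Lian–Yau [LY] and Zudilin [Z], Krattenthaler and Rivoal [KR1] proved that

$$\exp\Big(\sum_m A(m)H_{Lm}z^m\Big/\sum_m A(m)z^m\Big)$$

is integral for $1\le L\le\max N_j$. They also found integral roots of such series. Further roots were found in [D3, DRR].

Delaygue gave a necessary and sufficient condition for integrality for factorial ratios indexed by $\mathbb N$ [D1]. After [KR2], he did the same for ratios indexed by $\mathbb N^n$ [D2]. One-variable hypergeometric series with arbitrary rational parameters are treated in [DRR].

These results do not cover a general toric complete intersection, for two reasons. The monoid that indexes the series is usually not free. Moreover, the logarithmic periods contain additional terms with one negative index.

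Bleau and Sheridan [BS] stated three conjectures for the general case, recalled in §1.3:

- **A(1):** the "naive" mirror map, which omits the additional terms, is integral.
- **A(2):** its logarithm has nonnegative coefficients.
- **B:** the "true" mirror map is integral.

As they explain, the classical integrality conjecture [BvS, Conjecture 6.3.4] is a special case of B. The best previous results that I know of are the following.

- A(1) holds when the monoid is free [D2, BS]. So does B, if in addition there are no extra terms.
- A(2) holds in one variable [KR3, BS].
- Beukers and Vlasenko [BV] prove $p$-integrality, for all but finitely many $p$, for certain symmetric one-parameter families of hypersurfaces.
- Ganatra, Hanlon, Hicks, Pomerleano and Sheridan [G+] prove integrality for Greene–Plesser mirror pairs. According to [BS], the thesis of J. Schug proves an analogue for a broad class of complete intersections.

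### 1.2. The main theorem

Let $K$ be a lattice of finite rank. Let $(e_i)$ and $(f_j)$ be finite lists of linear forms $K\to\mathbb Z$ with

$$\sum_i e_i=\sum_j f_j .$$

Repetitions and common members are allowed. Let $\mathcal L$ be the combined list, and put

$$C=\{x\in K_{\mathbb R}:\ell(x)\ge0\ \ \forall \ell\in\mathcal L\},\qquad D=\{x\in K_{\mathbb R}:0\le\ell(x)<1\ \ \forall\ell\in\mathcal L\}.$$

We assume that $\mathcal L$ spans the dual of $K_{\mathbb R}$ and that $C$ has nonempty interior. Let $C_j$ be the set where $f_j<0$ and all other entries of $\mathcal L$ are $\ge0$.

Extend the factorial to negative integers by the "Roman" convention $(-n)!=(-1)^{n-1}/(n-1)!$ for $n\ge1$. For $x\in K_{\mathbb R}$ define

$$A(x)=\frac{\prod_i\lfloor e_i(x)\rfloor!}{\prod_j\lfloor f_j(x)\rfloor!},\qquad \Lambda(x)=\sum_i\lfloor e_i(x)\rfloor-\sum_j\lfloor f_j(x)\rfloor .$$

The Landau function $\Lambda$ is $K$-periodic and vanishes on $K+D$.

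Call a linear form $L:K\to\mathbb Z$ *small* if $0\le L<1$ on $D$. Every member of $\mathcal L$ is small, and small forms are nonnegative on $C$. Define

$$F=\sum_{k\in K\cap C}A(k)z^k,\qquad G_L=\sum_{k\in K\cap C}A(k)H_{L(k)}z^k,\qquad T_j=\sum_{k\in K\cap C_j}A(k)z^k .$$

The entries of $\mathcal L$ other than $f_j$ still span the dual space, so they embed the monoid $K\cap(C\cup C_j)$ in some $\mathbb N^n$. Series supported on this monoid can therefore be treated as ordinary power series.

**Theorem 1.** *Suppose that*

$$\Lambda(x)\ge1\quad\text{for all }x\in K_{\mathbb R}\setminus(K+D).\tag{$*$}$$

*Then $F$ is integral, $\exp(G_L/F)$ is integral for every small $L$, and $\exp(T_j/F)$ is integral for every $j$.*

*Conversely, suppose that $F$ is integral and $(*)$ fails. Then there is an $\ell\in\mathcal L$ such that $\exp(G_\ell/F)$ is $p$-integral for only finitely many primes $p$.*

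For the ratios (1) we have $D=[0,1/\max N_j)$. By Möbius inversion,

$$\Lambda(x)=\sum_j\#\{1\le i\le N_jx:\gcd(i,N_j)=1\}\qquad(0\le x<1).\tag{2}$$

So $(*)$ holds, and we recover the theorem of [KR1] quoted above.

If $K=\mathbb Z^n$ and all forms have nonnegative coefficients, append the coordinate forms to both lists. Then $(*)$ is Delaygue's condition, and we recover the integrality statements of [D2]. What is new is that the cone is arbitrary and that the series $T_j$ are included.

### 1.3. Toric complete intersections

We use the setting of [BS]. Let $I=I_1\sqcup\dots\sqcup I_r$ be a finite set divided into blocks, and let $(v_a)_{a\in I}$ generate $\mathbb Z^d$. Define $V:\mathbb Z^I\to\mathbb Z^d$ by $Vk=\sum_ak_av_a$. Assume that $K=\ker V$ contains a vector with all entries positive. Put

$$|k|_i=\sum_{a\in I_i}k_a,\qquad \Delta_i=\operatorname{conv}\big(\{0\}\cup\{v_a:a\in I_i\}\big),\qquad\Delta=\Delta_1+\dots+\Delta_r .$$

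The data are *Fano* if $0$ is the only interior lattice point of $\Delta$. Data coming from a nef partition have $\Delta$ reflexive, and so are Fano.

Take $e_i(k)=|k|_i$ and $f_a(k)=k_a$, so that $A(k)=\prod_i|k|_i!\big/\prod_ak_a!$. For $a\in I_i$, the series of [BS] are

$$\phi_0=F,\qquad\phi_a=G_{e_i}-G_{f_a},\qquad\tau_a=T_a .$$

The *naive* and *true* mirror maps are given by

$$\psi_a^{\rm n}=\exp(\phi_a/\phi_0),\qquad\psi_a^{\rm t}=\exp\big((\phi_a+\tau_a)/\phi_0\big).$$

Conjectures A(1), A(2) and B are stated for these series and all Fano data.

**Theorem 2.** *For Fano data, all $\psi_a^{\rm n}$ and all $\psi_a^{\rm t}$ are integral. Thus Conjectures A(1) and B of [BS] hold. Conversely, if every block has at least two elements and all $\psi_a^{\rm n}$ are integral, then the data are Fano.*

**Theorem 3.**

*(a) If $r=1$, or if $\Delta$ is reflexive, then $\log\psi_a^{\rm n}$ has nonnegative coefficients.*

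*(b) If moreover the data are Fano (which is automatic when $\Delta$ is reflexive), then*

$$\psi_a^{\rm n}=\prod_{0\ne k\in K\cap\mathbb N^I}(1-z^k)^{-b_k}\qquad\text{with all }b_k\in\mathbb N .$$

*(c) Conjecture A(2) is false for general Fano data. There are Fano data with $(r,d)=(3,4)$ for which $\log\psi_a^{\rm n}$ has a negative coefficient. There are Fano data with $(r,d)=(4,8)$ for which $\psi_a^{\rm n}$ itself has one.*

### 1.4. Roots

**Theorem 4.** *Let $K=\mathbb Z$, and let the $e_i$ and $f_j$ be positive integers. Assume that $(*)$ holds and that $\Lambda$ is nondecreasing on $[0,1)$. Let $h:\mathbb N\to\mathbb Q$ be any sequence with $h(0)=0$, and put $G^h=\sum_mA(m)h(m)z^m$. Then $\exp(G^h/F)$ is $p$-integral if and only if*

$$A(m)\Big(h(m)-\tfrac1p\,h(\lfloor m/p\rfloor)\Big)\in\mathbb Z_p\qquad\text{for all }m\ge1 .$$

By (2), this covers all the ratios (1). Suppose that $h\ne0$ and that $\exp(G^h/F)$ is integral. Applying the theorem to $h/u$ shows that the largest integer $u$ for which $\exp(G^h/F)^{1/u}$ is integral is given by

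$$v_p(u)=\min_{m\ge1}\ v_p\Big(A(m)\big(h(m)-\tfrac1p h(\lfloor m/p\rfloor)\big)\Big).\tag{3}$$

For $A(m)=(Nm)!/m!^N$ and $h(m)=H_{Nm}-H_m$, this is an unconditional formula for the Dwork–Kontsevich sequence. The minimum is over infinitely many $m$, and we do not settle the closed form that [KR1] obtains conditionally. Formula (3) does give new roots. For the intersection of two cubics in $\mathbb P^5$, it raises the root $36$ of [KR1] to the optimal value $180$ (Corollary 9).

**Sources of the method.** The reduction to congruences is due to Dwork [Dw], and $(*)$ adapts Delaygue's condition. The recursion in Proposition 6 is inspired by the "ghost terms" of Mellit and Vlasenko [MV]. Lemma 8 extends an observation made in [BS] for free monoids. Section 5 uses the first-passage decomposition of renewal theory.

## 2. A general Dwork congruence

Fix a prime $p$. Let $\sigma$ be the substitution $z^k\mapsto z^{pk}$, and put

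$$\partial U=U-p^{-1}U^\sigma .$$

We use the Dieudonné–Dwork lemma in several variables (see [KR2, Lemmas 1 and 2]):

> If a power series $U$ over $\mathbb Q_p$ has constant term $0$, then $\exp U$ is $p$-integral if and only if $\partial U$ is.

### 2.1. Removing one digit

For $n\in\mathbb Z$ define $n!_p\in\mathbb Z_p^\times$ as follows. Set $0!_p=1$, and let $n!_p/(n-1)!_p$ be $n$ if $p\nmid n$ and $1$ if $p\mid n$.

The extended factorial satisfies $n!/(n-1)!=n$ for $n\neq0$, and $0!=(-1)!=1$. Hence

$$n!=n!_p\cdot p^{\lfloor n/p\rfloor+[n<0]}\cdot\lfloor n/p\rfloor!\qquad(n\in\mathbb Z),\tag{4}$$

where $[n<0]$ is $1$ if $n<0$ and $0$ otherwise. Indeed, both sides equal $1$ at $n=0$, and they have the same ratios of consecutive values.

For $x\in K_{\mathbb R}$ put

$$W(x)=p^{\Lambda(x/p)}\,\frac{\prod_i\lfloor e_i(x)\rfloor!_p}{\prod_j\lfloor f_j(x)\rfloor!_p}.$$

Since $\lfloor\lfloor t\rfloor/p\rfloor=\lfloor t/p\rfloor$, equation (4) gives

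$$W(x)A(x/p)=\begin{cases}A(x),&x\in C,\\ pA(x),&x\in C_j.\end{cases}\tag{5}$$

For fixed $x$ and large $s$ we have $A(x/p^s)=1$, because every floor involved is $0$ or $-1$.

**For the rest of §2 assume $(*)$.** Then $\Lambda\ge0$, so $W$ takes values in $\mathbb Z_p$. Iterating (5) shows that $A(x)\in\mathbb Z_p$ for $x\in C$. Hence $F$ and $1/F$ are $p$-integral.

**Lemma 5.**

*(i) $W(x+p^sm)\equiv W(x)\pmod{p^s}$ for $m\in K$ and $s\ge1$.*

*(ii) $W(x)\equiv0\pmod p$ if $x/p\notin K+D$.*

*Proof.* Let $\varepsilon$ be the product of all units of $\mathbb Z/p^s\mathbb Z$. Then $(n+p^st)!_p\equiv\varepsilon^t\,n!_p\pmod{p^s}$ for all $n,t\in\mathbb Z$. The powers of $\varepsilon$ cancel in $W$, because $\sum e_i(m)=\sum f_j(m)$. The power of $p$ is unchanged, because $\Lambda$ is periodic. This proves (i). Part (ii) is immediate from $(*)$. ∎

### 2.2. The congruence

Call a function $\Phi:K_{\mathbb R}\to\mathbb Z_p$ *admissible* if

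$$\Phi\big((m+y)/p^n\big)=\Phi(m/p^n)\qquad\text{for all }m\in K,\ y\in D,\ n\ge0 .$$

If $L$ is small, then $\lfloor L(m+y)/p^n\rfloor=\lfloor L(m)/p^n\rfloor$. So any $\mathbb Z_p$-valued function of the numbers $\lfloor L(x)\rfloor$, with $L$ small, is admissible. Examples are $W$, the indicator functions $\mathbf 1_C$ and $\mathbf 1_{C_j}$, and $A\mathbf 1_C$.

For admissible $\Phi$ and $s\ge0$, define

$$\Phi_s(x)=W(x)W(x/p)\cdots W(x/p^{s-1})\,\Phi(x/p^s),\qquad S_s=S_s(\Phi)=\sum_{k\in K}\Phi_s(k)z^k .$$

Thus $\Phi_0=\Phi$, and every $\Phi_s$ is admissible.

**Proposition 6.** *Let $\Phi$ be admissible and supported on $C\cup C_j$ for some $j$. Then*

$$\frac{S_s}{F}\equiv\Big(\frac{S_{s-1}}{F}\Big)^{\sigma}\pmod{p^s}\qquad\text{for all }s\ge1 .$$

*Proof.* **Step 1: cuts.** The translates $m+D$, for $m\in K$, are disjoint. Indeed, $x\in m+D$ forces $\ell(m)=\lfloor\ell(x)\rfloor$ for all $\ell\in\mathcal L$.

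Say that $n\ge1$ is a *cut* of $k\in K$ if $k/p^n\in K+D$. In that case there is a unique decomposition

$$k=a+p^nm,\qquad a\in K\cap p^nD,\quad m\in K,$$

and we write $a=a_n(k)$. Translating $k$ by an element of $p^nK$ changes neither the property that $n$ is a cut nor the value $a_n(k)$.

Define $\rho_n,\eta_n:K\to\mathbb Z_p$ by $\eta_0=1$ and, for $n\ge1$,

$$\rho_n(k)=\eta_{n-1}(k)\,W(k/p^{n-1}),\qquad
\eta_n(k)=\begin{cases}\rho_n(k)-\rho_n(a_n(k))&\text{if $n$ is a cut of $k$},\\ \rho_n(k)&\text{otherwise.}\end{cases}$$

These functions do not depend on $\Phi$. We claim that for $k,m\in K$ and $N\ge n\ge0$,

$$\eta_n(k)\equiv0\pmod{p^n},\qquad\eta_n(k+p^Nm)\equiv\eta_n(k)\pmod{p^N}.\tag{6}$$

This is clear for $n=0$. Let $N\ge n\ge1$, assume (6) for $n-1$, and put $k'=k+p^Nm$. Then

$$\begin{aligned}\rho_n(k')-\rho_n(k)={}&\big(\eta_{n-1}(k')-\eta_{n-1}(k)\big)\,W(k'/p^{n-1})\\&+\eta_{n-1}(k)\big(W(k'/p^{n-1})-W(k/p^{n-1})\big).\end{aligned}$$

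The first term is divisible by $p^N$, by induction. The second is divisible by $p^{n-1}p^{N-n+1}$, by induction and Lemma 5(i). Hence

$$\rho_n(k+p^Nm)\equiv\rho_n(k)\pmod{p^N}.\tag{7}$$

This gives the second congruence in (6). If $n$ is a cut of $k$, the first congruence is (7) with $N=n$. If it is not a cut, then $p\mid W(k/p^{n-1})$ by Lemma 5(ii), and $p^{n-1}\mid\eta_{n-1}(k)$. This proves (6).

**Step 2: a recurrence.** For $1\le n\le s$ we have $\Phi_{s-n+1}(k/p^{n-1})=W(k/p^{n-1})\,\Phi_{s-n}(k/p^n)$. Therefore

$$\eta_{n-1}(k)\,\Phi_{s-n+1}(k/p^{n-1})-\eta_n(k)\,\Phi_{s-n}(k/p^n)=\big(\rho_n(k)-\eta_n(k)\big)\,\Phi_{s-n}(k/p^n).$$

The right side is $0$ unless $n$ is a cut of $k$. If $n$ is a cut, with $k=a+p^nm$, then by admissibility it equals $\rho_n(a)\Phi_{s-n}(m)$.

Sum over $n=1,\dots,s$. The left side telescopes to $\Phi_s(k)-\eta_s(k)\Phi(k/p^s)$, which is congruent to $\Phi_s(k)$ modulo $p^s$. Multiplying by $z^k$ and summing over $k$, we get

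$$S_s\equiv\sum_{n=1}^sR_n\,S_{s-n}^{\sigma^n}\pmod{p^s},\qquad\text{where }R_n=\sum_{a\in K\cap p^nD}\rho_n(a)z^a .\tag{8}$$

Each $R_n$ is a polynomial supported on $C$, and it is divisible by $p^{n-1}$ by (6).

For the particular function $\Phi=A\mathbf 1_C$, equation (5) gives $S_s=F$ for all $s$. So (8) also gives

$$F\equiv\sum_{n=1}^sR_n\,F^{\sigma^n}\pmod{p^s}.\tag{9}$$

**Step 3: induction on $s$.** Put $E_t=S_t/F$, and suppose that $E_t\equiv E_{t-1}^\sigma\pmod{p^t}$ for $1\le t<s$. For $s=1$ this assumes nothing. Chaining these congruences gives

$$E_{s-n}^{\sigma^n}\equiv E_{s-1}^\sigma\pmod{p^{s-n+1}}\qquad(1\le n\le s).$$

Since $p^{n-1}\mid R_n$, equations (8) and (9) yield

$$S_s\equiv\sum_{n=1}^sR_nF^{\sigma^n}E_{s-n}^{\sigma^n}\equiv\Big(\sum_{n=1}^sR_nF^{\sigma^n}\Big)E_{s-1}^\sigma\equiv F\,E_{s-1}^\sigma\pmod{p^s}.$$

Divide by $F$. ∎

**Corollary 7.** *Let $\gamma:K_{\mathbb R}\to\mathbb Q_p$ be supported on $C\setminus D$, and suppose that $A\gamma$ is admissible. Put*

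$$G[\gamma]=\sum_{k\in K\cap C}A(k)\Big(\sum_{s\ge0}p^{-s}\gamma(k/p^s)\Big)z^k .$$

*Then $\partial(G[\gamma]/F)$ is $p$-integral.*

*Proof.* The inner sum is finite, since $k/p^s\in D$ for large $s$. Take $\Phi=A\gamma$. By (5), $\Phi_s(k)=A(k)\gamma(k/p^s)$, so $G[\gamma]=\sum_{s\ge0}p^{-s}S_s$. Hence

$$\partial\Big(\frac{G[\gamma]}F\Big)=\frac{S_0}F+\sum_{s\ge1}p^{-s}\Big(\frac{S_s}F-\Big(\frac{S_{s-1}}F\Big)^\sigma\Big).$$

Each coefficient of the right side is a finite sum. Every term is $p$-integral by Proposition 6. ∎

## 3. Proof of Theorem 1

Assume $(*)$, and let $p$ be any prime. We saw in §2.1 that $F$ is $p$-integral. By the Dieudonné–Dwork lemma, it remains to show that $\partial(G_L/F)$ and $\partial(T_j/F)$ are $p$-integral.

**The series $G_L$.** Let $H_n^*=\sum_{1\le i\le n,\ p\nmid i}1/i$, which lies in $\mathbb Z_p$. Grouping the terms of $H_n$ by their valuation gives

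$$H_n=\sum_{s\ge0}p^{-s}H^*_{\lfloor n/p^s\rfloor},\qquad H_n=H_n^*+p^{-1}H_{\lfloor n/p\rfloor}.\tag{10}$$

Let $\gamma(x)=H^*_{\lfloor L(x)\rfloor}$ on $C$, and $\gamma=0$ elsewhere. As $L$ is small, $\gamma$ vanishes on $D$ and $A\gamma$ is admissible. By (10), $G[\gamma]=G_L$, so Corollary 7 applies.

**The series $T_j$.** Take $\Phi=\mathbf 1_{C_j}$. By (5),

$$\Phi_s(k)=p^sA(k)/A(k/p^s)\qquad(k\in K\cap C_j),$$

and $\Phi_s$ vanishes outside $C_j$. So each coefficient of $U_s:=p^{-s}S_s$ equals the corresponding coefficient of $T_j$ once $s$ is large. Proposition 6, divided by $p^s$, says that

$$U_s/F-p^{-1}(U_{s-1}/F)^\sigma$$

is $p$-integral. Each coefficient of this series equals that of $\partial(T_j/F)$ once $s$ is large. This proves the first half of the theorem.

**The converse.** Suppose that $F$ is integral and that $\Lambda(x_0)\le0$ for some $x_0\notin K+D$.

The set $(x_0+K)\cap C$ is nonempty, since $C$ has nonempty interior. Choose a point $x$ in it that minimizes $\sum_{\ell\in\mathcal L}\ell(x)$. Then $x\in C\setminus D$ and $\Lambda(x)\le0$. By minimality, $x-m\notin C$ for all nonzero $m\in K\cap C$.

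The floors $\lfloor\ell(x+y)\rfloor$, for $\ell\in\mathcal L$, equal $\lfloor\ell(x)\rfloor$ for all sufficiently short $y\in C$. So for every large $p$ there is a $k\in K\cap C$ with

$$\lfloor\ell(k)/p\rfloor=\lfloor\ell(x)\rfloor\qquad\text{for all }\ell\in\mathcal L .$$

Whether $x-m$ lies in $C$ depends only on these floors. Hence

$$k-pm\notin C\qquad\text{for all nonzero }m\in K\cap C.\tag{11}$$

Equation (5) does not use $(*)$, and it gives $A(k)=W(k)A(x)$. For large $p$ the fixed rational number $A(x)$ is a $p$-adic unit, so $v_p(A(k))=\Lambda(x)$. As $F$ is integral, $\Lambda(x)=0$ and $A(k)$ is a unit.

Now let $G=\sum_{\ell\in\mathcal L}c_\ell G_\ell$, with fixed integers $c_\ell$ such that

$$\sum_\ell c_\ell H_{\lfloor\ell(x)\rfloor}\ne0 .\tag{12}$$

By (11), the coefficient of $z^k$ in $FF^\sigma\,\partial(G/F)=GF^\sigma-p^{-1}G^\sigma F$ is $A(k)\sum_\ell c_\ell H_{\ell(k)}$. By (10) and (12), this number has valuation $-1$ for large $p$. So **under (12), $\exp(G/F)$ fails to be $p$-integral for every large $p$.**

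Since $x\in C\setminus D$, some $\ell$ has $\lfloor\ell(x)\rfloor\ge1$. Take $G=G_\ell$. ∎

## 4. Proof of Theorem 2

The forms of §1.3 satisfy the standing assumptions of §1.2. Put

$$\Pi=\{y\in\mathbb R_{\ge0}^I:\ |y|_i<1\text{ for all }i\}.$$

**Lemma 8.** *The following are equivalent:*

*(i) the data are Fano;*

*(ii) if $y\in\Pi$ and $Vy\in\mathbb Z^d$, then $Vy=0$;*

*(iii) condition $(*)$ holds.*

*Proof.* We have $\Delta=V(\overline\Pi)$, so $\operatorname{int}\Delta=V(\operatorname{int}\Pi)$. Adding a sufficiently small positive multiple of a positive vector of $K$ moves any given point of $\Pi$ into $\operatorname{int}\Pi$, without changing its image. Hence $\operatorname{int}\Delta=V(\Pi)$, and (i) is equivalent to (ii).

For $x\in K_{\mathbb R}$, let $\{x\}\in[0,1)^I$ be the vector of fractional parts. Then

$$\Lambda(x)=\sum_i\big\lfloor|\{x\}|_i\big\rfloor\ge0,$$

with equality if and only if $\{x\}\in\Pi$. In that case $x\in K+D$ if and only if $V\{x\}=0$, because $D=\Pi\cap K_{\mathbb R}$.

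Finally, since $V(\mathbb Z^I)=\mathbb Z^d$, the vectors $\{x\}$ with $x\in K_{\mathbb R}$ are exactly the $y\in[0,1)^I$ with $Vy\in\mathbb Z^d$. So (ii) is equivalent to (iii). ∎

For Fano data, Theorem 1 now shows that $\exp(G_{e_i}/F)$, $\exp(G_{f_a}/F)$ and $\exp(T_a/F)$ are integral. They have constant term $1$, so $\psi_a^{\rm n}$ and $\psi_a^{\rm t}$ are integral.

Conversely, suppose that the data are not Fano and that every block has at least two elements. The series $F$ is integral, since its coefficients are products of multinomial coefficients. Take $x\in C\setminus D$ with $\Lambda(x)=0$, as in §3.

Since $\Lambda(x)=0$, we have $\lfloor|x|_i\rfloor=\sum_{b\in I_i}\lfloor x_b\rfloor$ for every $i$. Since $x\notin D$, some $b$ has $\lfloor x_b\rfloor\ge1$. Choose $a\ne b$ in the same block $I_i$. Then $\lfloor|x|_i\rfloor>\lfloor x_a\rfloor$, so $G=G_{e_i}-G_{f_a}$ satisfies (12). Hence $\psi_a^{\rm n}$ is not integral. ∎

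## 5. Proof of Theorem 3

For $J\subseteq\{1,\dots,r\}$, let $\mathcal C_J$ be the real cone generated by the $v_a$ with $a\in\bigcup_{i\in J}I_i$. Under the hypothesis of (a),

$$\mathcal C_J\cap\mathcal C_{J^c}=\{0\}\qquad\text{for every }J.\tag{13}$$

This is trivial for $r=1$. If $\Delta$ is reflexive, it is cut out by inequalities $\lambda\le1$ with integral linear forms $\lambda$. For each such $\lambda$, the nonnegative integers $\max_{\Delta_i}\lambda$ have sum at most $1$. So $\lambda\le0$ on $\mathcal C_J$ or on $\mathcal C_{J^c}$. The cone $\mathcal C_J\cap\mathcal C_{J^c}$ therefore lies in the bounded set $\Delta$, which proves (13).

### 5.1. Proof of (a)

A *path* is an $r$-tuple $\pi=(\pi_1,\dots,\pi_r)$, where $\pi_i$ is a finite word in the alphabet $I_i$. Its *content* $c(\pi)\in\mathbb N^I$ counts the occurrences of each letter. Its *weight* is $Vc(\pi)$. We also give the monomial $z^k$ the weight $Vk$.

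Concatenations and prefixes of paths are taken componentwise. A path is a *first passage* if no proper prefix has the same weight. For $w\in\mathbb Z^d$, let $\Gamma_w$ be the sum of $z^{c(\pi)}$ over all paths of weight $w$. Let $P_w$ be the same sum over first passages of weight $w$. Then $\Gamma_0=\phi_0$. We claim that

$$\Gamma_w=P_w\,\Gamma_0 .\tag{14}$$

Let $\alpha$ and $\beta$ be two prefixes of the same path, both of weight $w$. Let $\alpha\wedge\beta$ consist of the shorter word in each component, and let $w'$ be its weight. Let $J$ be the set of $i$ for which $\alpha_i$ is longer than $\beta_i$.

Comparing $\alpha\wedge\beta$ with $\alpha$ gives $w-w'\in\mathcal C_J$. Comparing it with $\beta$ gives $w-w'\in\mathcal C_{J^c}$. By (13), $w'=w$.

So a path of weight $w$ has a unique minimal prefix of weight $w$. Equivalently, it factors uniquely as a first passage of weight $w$ followed by a path of weight $0$. This proves (14).

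Fix $a\in I_i$, and put $y=\sum_{b\in I_i\setminus\{a\}}z_b$. Differentiating the binomial expansion of $(1-y)^{-n-1-t}$ at $t=0$ gives

$$\frac{-\log(1-y)}{(1-y)^{n+1}}=\sum_{j\ge0}\binom{n+j}{j}(H_{n+j}-H_n)\,y^j .$$

Multiply by $z_a^n$ and sum over $n\ge0$. Then multiply by the factors for the other blocks. This shows that $\phi_a$ is the part of weight $0$ of

$$-\log(1-y)\prod_{l=1}^r\Big(1-\sum_{b\in I_l}z_b\Big)^{-1}=-\log(1-y)\sum_w\Gamma_w .$$

By Witt's identity [Lo, Ch. 5], $1-y=\prod_{m\ne0}(1-z^m)^{N_m}$. Here $N_m\in\mathbb N$ is the number of Lyndon words of content $m$ in the alphabet $I_i\setminus\{a\}$. With (14), we obtain

$$\frac{\phi_a}{\phi_0}=\sum_{m\ne0}N_m\sum_{n\ge1}\frac{z^{nm}}{n}\,P_{-nVm}.\tag{15}$$

All coefficients on the right are nonnegative. ∎

### 5.2. Proof of (b)

For $g\ge1$, let $g\pi$ be the path obtained by repeating each letter of $\pi$ exactly $g$ times. We claim that $g\pi$ is a first passage if and only if $\pi$ is.

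Let $w$ be the weight of $\pi$. A proper prefix of $\pi$ of weight $w$ gives a proper prefix of $g\pi$ of weight $gw$.

Conversely, a proper prefix of $g\pi$ has content $g\,c(\alpha)+t$, where $\alpha$ is a proper prefix of $\pi$ and $t/g\in\Pi$. If its weight is $gw$, then $V(t/g)=w-Vc(\alpha)$ lies in $\mathbb Z^d$. By Lemma 8(ii) it is $0$, so $\alpha$ has weight $w$. This proves the claim.

Let $\operatorname{run}(\pi)$ be the greatest common divisor of the lengths of all maximal runs of equal letters in the words of $\pi$. It is $0$ for the empty path. Let $Q_{w,l}$ be the sum of $z^{c(\pi)}$ over first passages of weight $lw$ with $\gcd(l,\operatorname{run}(\pi))=1$.

Sort the first passages of weight $nw$ by $g=\gcd(n,\operatorname{run}(\pi))$. The claim gives

$$P_{nw}(z)=\sum_{gl=n}Q_{w,l}(z^g).$$

Substituting in (15), we get

$$\frac{\phi_a}{\phi_0}=\sum_{g\ge1}\frac{B(z^g)}g,\qquad\text{where }B(z)=\sum_{m\ne0}\sum_{l\ge1}\frac{N_m}{l}\,z^{lm}\,Q_{-Vm,\,l}(z).$$

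Write $B=\sum b_kz^k$. The $b_k$ are nonnegative rationals, indexed by the nonzero $k\in K\cap\mathbb N^I$, and $\psi_a^{\rm n}=\prod_k(1-z^k)^{-b_k}$.

If some $b_k$ were not an integer, take such a $k$ of least total degree. Then the coefficient of $z^k$ in $\psi_a^{\rm n}$ would not be an integer, contrary to Theorem 2. ∎

### 5.3. Proof of (c)

Let $n\in\{2,3\}$. Take $n$ blocks $I_1,\dots,I_n$ of size $n$, and one block $I_{n+1}$ of size $2$. Let $K\cong\mathbb Z^n$ consist of the integer vectors that are constant, equal to $m_i$, on each $I_i$ with $i\le n$, and equal to $M=m_1+\dots+m_n$ on $I_{n+1}$.

This sublattice is saturated and contains a positive vector. Let $V$ be the quotient map $\mathbb Z^I\to\mathbb Z^I/K\cong\mathbb Z^d$, where $d=n^2-n+2$.

In the coordinates $m_i$, for $x\in[0,1)^n$,

$$\Lambda(x)=\sum_{i=1}^n\lfloor nx_i\rfloor+\big\lfloor2\{x_1+\dots+x_n\}\big\rfloor .$$

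Suppose that $\Lambda(x)=0$. Then every $x_i<1/n$, so $\sum x_i<1$. The last term then forces $\sum x_i<1/2$, so $x\in D$. Thus $(*)$ holds, and the data are Fano by Lemma 8.

Let $y_1,\dots,y_n$ be the monomials corresponding to the standard basis of $K\cong\mathbb Z^n$. Then

$$\phi_0=\sum_{m\in\mathbb N^n}\binom{2M}{M}\prod_{i=1}^n\frac{(nm_i)!}{m_i!^n}\,y_i^{m_i}.$$

For $a\in I_{n+1}$, the series $\phi_a$ is the same sum with the extra factor $H_{2M}-H_M$.

Work modulo $(y_1^2,\dots,y_n^2)$, and put $Y=n!\,(y_1+\dots+y_n)$. Then $Y^4\equiv0$, and the part of degree $M$ of $\phi_0$ is $\binom{2M}MY^M/M!$. So

$$\phi_0\equiv1+2Y+3Y^2+\tfrac{10}3Y^3,\qquad\phi_a\equiv Y+\tfrac74Y^2+\tfrac{37}{18}Y^3 .$$

Therefore

$$\log\psi_a^{\rm n}\equiv Y-\tfrac14Y^2-\tfrac49Y^3,\qquad\psi_a^{\rm n}\equiv1+Y+\tfrac14Y^2-\tfrac{19}{36}Y^3 .$$

For $n=2$, the coefficient of $y_1y_2$ in $\log\psi_a^{\rm n}$ is $-2$. For $n=3$, the coefficient of $y_1y_2y_3$ in $\psi_a^{\rm n}$ is $-\frac{19}{36}\cdot6^4=-684$. ∎

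## 6. Proof of Theorem 4

Here $C=[0,\infty)$ and $D\subseteq[0,1)$, so the form $x\mapsto x$ is small. By (5),

$$v_p(A(x))=\sum_{l\ge1}\Lambda(x/p^l)\qquad(x\ge0).$$

Let $m\ge1$ be an integer, and let $m\le x<m+1$. Then $x/p^l$ and $m/p^l$ have the same integer part. So $\Lambda(x/p^l)\ge\Lambda(m/p^l)$, by periodicity and monotonicity. Hence $A(x)/A(m)\in\mathbb Z_p$.

Thus Corollary 7 applies to $\gamma_m=A(m)^{-1}\mathbf 1_{[m,m+1)}$. Since $G[\gamma_m]=z^m+O(z^{m+1})$, we obtain

$$Z_m:=\partial\big(G[\gamma_m]/F\big)\in z^m+z^{m+1}\mathbb Z_p[[z]].\tag{16}$$

Put $\delta(m)=h(m)-p^{-1}h(\lfloor m/p\rfloor)$, so that $\delta(0)=0$. Telescoping gives $h(k)=\sum_{s\ge0}p^{-s}\delta(\lfloor k/p^s\rfloor)$. Hence $G^h=\sum_{m\ge1}A(m)\delta(m)\,G[\gamma_m]$, and

$$\partial(G^h/F)=\sum_{m\ge1}A(m)\delta(m)\,Z_m .$$

If all $A(m)\delta(m)$ lie in $\mathbb Z_p$, this series is $p$-integral. Otherwise, let $m$ be the least index with $A(m)\delta(m)\notin\mathbb Z_p$. By (16), the coefficient of $z^m$ is then not in $\mathbb Z_p$. The Dieudonné–Dwork lemma completes the proof. ∎

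As an application, consider $c\ge2$ equations of degree $N\ge2$. Put

$$A_1(m)=\frac{(Nm)!}{m!^N},\qquad A=A_1^{\,c},\qquad h(m)=H_{Nm}-H_m,\qquad E=\exp(G^h/F).$$

The canonical coordinate is $q=zE^{cN}$. The roots of $E$ obtained in [KR1] involve only primes $p\le N$. The next result decides exactly which larger primes occur.

**Corollary 9.** *Let $p>N$ be prime. Then $E^{1/p}$ is integral if and only if $H_{Na}\equiv H_a\pmod p$ for all integers $1\le a<p/N$. This condition holds whenever $p=N+2$ is prime.*

*For $N=3$ and $c=2$, the largest $u$ such that $(q/z)^{1/u}$ is integral is $180$.*

*Proof.* By (3), we must decide when $p\mid A(m)\delta(m)$ for all $m\ge1$. For $1\le a<p/N$, the number $A(a)$ is a $p$-adic unit and $\delta(a)=h(a)$. So the stated condition is necessary.

For sufficiency, Theorems 1 and 4 applied to $A_1$ give

$$A_1(m)\delta(m)\in\mathbb Z_p\qquad\text{for every prime }p\text{ and all }m\ge1.\tag{17}$$

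If $p\mid A_1(m)$, then $p\mid A(m)\delta(m)$, because $c\ge2$. Otherwise $\lfloor N\{m/p\}\rfloor=0$, so $m=pj+a$ with $0\le a<p/N$. Then $\lfloor Nm/p\rfloor=Nj$, and (10) gives $\delta(m)=H^*_{Nm}-H^*_m$.

Since $p$ is odd, $H^*_{n+p}\equiv H^*_n\pmod p$. Thus $\delta(m)\equiv H_{Na}-H_a\equiv0\pmod p$, as required.

If $p=N+2$, only $a=1$ occurs, and $H_{p-2}=H_{p-1}-\frac1{p-1}\equiv1\pmod p$.

Finally, let $N=3$ and $c=2$. We have just shown that $E^{1/5}$ is integral. Also $6\mid A_1(m)$ for $m\ge1$, since $A_1(m)/6$ counts the partitions of a $3m$-element set into three $m$-element sets. By (17), the minimum in (3) is at least $1$ for $p=2$ and $p=3$. Hence $E^{1/30}=(q/z)^{1/180}$ is integral. This is optimal, because $q/z=1+180z+O(z^2)$. ∎

## References

[BvS] V. Batyrev, D. van Straten, *Generalized hypergeometric functions and rational curves on Calabi–Yau complete intersections in toric varieties*, Comm. Math. Phys. 168 (1995), 493–533.

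[BV] F. Beukers, M. Vlasenko, *Dwork crystals III: from excellent Frobenius lifts towards supercongruences*, Int. Math. Res. Not. 2023, no. 23, 20433–20483.

[BS] S. Bleau, N. Sheridan, *On the positivity and integrality of coefficients of mirror maps*, arXiv:2409.07601.

[D1] E. Delaygue, *Critère pour l'intégralité des coefficients de Taylor des applications miroir*, J. Reine Angew. Math. 662 (2012); arXiv:0912.3776.

[D2] E. Delaygue, *A criterion for the integrality of the Taylor coefficients of mirror maps in several variables*, Adv. Math. 234 (2013); arXiv:1108.4352.

[D3] E. Delaygue, *Intégralité des coefficients de Taylor de racines d'applications miroir*, arXiv:1012.2331.

[DRR] E. Delaygue, T. Rivoal, J. Roques, *On Dwork's p-adic formal congruences theorem and hypergeometric mirror maps*, Mem. Amer. Math. Soc. 246 (2017); arXiv:1309.5902.

[Dw] B. Dwork, *On p-adic differential equations IV*, Ann. Sci. École Norm. Sup. (4) 6 (1973), 295–316.

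[G+] S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, *Integrality of mirror maps and arithmetic homological mirror symmetry for Greene–Plesser mirrors*, Adv. Math. 481 (2025), 110535.

[KR1] C. Krattenthaler, T. Rivoal, *On the integrality of the Taylor coefficients of mirror maps*, arXiv:0709.1432. See also Duke Math. J. 151 (2010), 175–218, and Part II, arXiv:0907.2578.

[KR2] C. Krattenthaler, T. Rivoal, *Multivariate p-adic formal congruences and integrality of Taylor coefficients of mirror maps*, arXiv:0804.3049.

[KR3] C. Krattenthaler, T. Rivoal, *Analytic properties of mirror maps*, J. Aust. Math. Soc. 92 (2012); arXiv:1102.5375.

[LY] B. H. Lian, S.-T. Yau, *Integrality of certain exponential series*, in: Lectures in Algebra and Geometry (Taipei, 1995), International Press, 1998, 215–227.

[Lo] M. Lothaire, *Combinatorics on Words*, Addison-Wesley, 1983.

[MV] A. Mellit, M. Vlasenko, *Dwork's congruences for the constant terms of powers of a Laurent polynomial*, Int. J. Number Theory 12 (2016), 313–321.

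[Z] W. Zudilin, *Integrality of power expansions related to hypergeometric series*, Math. Notes 71 (2002), 604–616.
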